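\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathbb L}
\newcommand{\WW}{\mathbf W}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\skel}{skel}
\DeclareMathOperator{\relint}{relint}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\Hess}{Hess}

\title{Weinstein Neighbourhoods of Singular Lagrangians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Lambda$ be a compact subanalytic isotropic subset of a real analytic symplectic manifold, with arbitrary singularities. We prove that $\Lambda$ has a basis of neighbourhoods that are Weinstein domains, and that their completion is canonical. It follows that every Liouville manifold with a subanalytic isotropic skeleton is exact symplectomorphic to a Weinstein manifold.

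We also prove that a skeleton which is a union of Lagrangian submanifolds determines its Liouville manifold, once the symplectic form is known on its Zariski tangent spaces. We apply this to identify open Batyrev--Borisov complete intersections with the Weinstein manifolds of fanifolds, as conjectured by Ko\v{z}evnikov.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(X,\lambda)$ be a \emph{Liouville domain}, with symplectic form $\omega=d\lambda$, Liouville vector field $Z$, Liouville flow $\Phi^t$ and completion $\widehat X$. The backward flow contracts $X$ onto its \emph{skeleton} $\skel(X)=\bigcap_{t\ge0}\Phi^{-t}(X)$. The domain is \emph{Weinstein} if $Z$ is gradient-like for a Morse function that has $\partial X$ as a regular level set. The basic example is the disc cotangent bundle of a closed manifold $L$. By Weinstein's neighbourhood theorem \cite{Wei71}, this example is universal: every closed Lagrangian submanifold, in any symplectic manifold, has arbitrarily small neighbourhoods of this form.

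Kontsevich \cite{Kon} proposed to think of a general Weinstein manifold as a neighbourhood of a singular Lagrangian, and to compute its Fukaya category locally on that Lagrangian. The categorical side of this proposal is now well developed, notably through the work of Ganatra, Pardon and Shende \cite{GPS}, and it drives many proofs of homological mirror symmetry. Gammage and Shende \cite{GS22} and Zhou \cite{Zhou} computed skeleta of very affine hypersurfaces, and Ko\v{z}evnikov \cite{Koz} did the same for open Batyrev--Borisov complete intersections. In the other direction, \cite{GS23} builds a Weinstein manifold with a prescribed skeleton out of a \emph{fanifold}.

The geometric side has lagged behind, and two basic questions have been answered only for special singularities. Does a singular Lagrangian have a Weinstein neighbourhood? And to what extent does it determine that neighbourhood? The gap is felt in practice. For instance, the very affine varieties of \cite{Koz} have the same skeleta as certain manifolds from \cite{GS23}, but the identification of the two spaces is left as a conjecture in \cite[Section 9.3]{Koz} for want of a neighbourhood theorem. In this paper, we answer the first question for all subanalytic singularities, and give two answers to the second.

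\subsection{Main results}

One cannot ask for a given singular Lagrangian to be the skeleton of a smooth Liouville form; this already fails for plane curves (Example \ref{ex:five}). The feature of a skeleton that does generalise is the shrinking family of domains $\Phi^{-t}(X)$.

\begin{definition}\label{def:collapse}
A \emph{Liouville collapse} onto a compact subset $\Lambda$ of a symplectic manifold $(M,\omega)$ is a smooth family of Liouville domains $(W_s,\lambda_s)$, $s\in(0,1]$, such that
\begin{enumerate}[(1)]
\item $W_s\subset M$ has codimension zero and $d\lambda_s=\omega$;
\item for $s'<s$, we have $W_{s'}\subset\inte W_s$ and $\lambda_s-\lambda_{s'}$ is exact on $W_{s'}$;
\item $\bigcap_sW_s=\Lambda$.
\end{enumerate}
If $\Lambda$ is subanalytic, the collapse is \emph{normalised} when $\lambda_s$ integrates to zero over all subanalytic loops in $\Lambda$.
\end{definition}

Throughout, $\widehat X\cong\widehat Y$ means that there is an \emph{exact symplectomorphism}, i.e.\ a diffeomorphism that pulls $\lambda_Y$ back to $\lambda_X$ plus an exact form. A subanalytic set is \emph{isotropic} if the strata of a subanalytic stratification are isotropic. With this in mind, our main result is the following.

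\begin{theorem}[Main theorem]\label{thm:main}
Let $\Lambda$ be a compact subanalytic isotropic subset of a real analytic symplectic manifold $(M,\omega)$. Then there exists a normalised Liouville collapse $(W_s,\lambda_s)$ onto $\Lambda$ with the following properties.
\begin{enumerate}[(i)]
\item Each $W_s$ carries a Weinstein structure whose Liouville form differs from $\lambda_s$ by an exact form, and whose critical points have index at most $\dim\Lambda$.
\item The inclusion $\Lambda\hookrightarrow W_s$ is a homotopy equivalence.
\item If $(V_s,\mu_s)$ is any normalised Liouville collapse onto $\Lambda$, then $\widehat V_{s'}\cong\widehat W_s$ for all $s,s'$.
\end{enumerate}
\end{theorem}

Thus $\Lambda$ has a canonical finite type Weinstein manifold $\WW(\Lambda):=\widehat W_s$, which plays the role of its cotangent bundle. The set $\Lambda$ may have non-isolated singularities, tangent sheets, boundary and components of different dimensions, and no polarisation is needed. For example, the theorem applies to every compact complex Lagrangian subvariety of a holomorphic symplectic manifold, equipped with the real part of the symplectic form.

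The neighbourhoods are explicit. If $\rho_k$ behaves like the squared distance to the $k$-dimensional strata of a suitable stratification, then they are given by
\begin{equation}\label{eq:domain}
\bigl(\cdots\bigl((\rho_0-\delta_0)\rho_1-\delta_1\bigr)\rho_2-\cdots\bigr)\rho_n-\delta_n\le0,\qquad 1\gg\delta_0\gg\dots\gg\delta_n>0 .
\end{equation}

There are Liouville domains that are not Weinstein \cite{McD91}, and there are few general criteria for a Liouville manifold to be Weinstein. Theorem \ref{thm:main} gives one that involves only the skeleton as a set and makes no assumption on the dynamics of $Z$.

\begin{theorem}\label{thm:weinstein}
Let $X$ be a Liouville domain whose skeleton is subanalytic and isotropic, for some real analytic structure in which $\omega$ is analytic. Then $\widehat X\cong\WW(\skel X)$. In particular, $\widehat X$ is exact symplectomorphic to the completion of a Weinstein domain.
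\end{theorem}

Next, we ask how much of the embedding of a skeleton is needed to recover the manifold. The \emph{Zariski tangent space} $T_x\Lambda$ of a subset $\Lambda$ of a manifold is the common kernel of $d_xh$ over all smooth functions $h$ vanishing on $\Lambda$. A \emph{diffeomorphism} of such subsets is a bijection which, together with its inverse, extends locally to smooth maps. It induces isomorphisms of Zariski tangent spaces.

\begin{theorem}\label{thm:darboux}
Let $X_0$, $X_1$ be Liouville domains of the same dimension, and suppose that $\skel X_0$ is a countable union of (locally closed) Lagrangian submanifolds. Let $f\colon\skel X_0\to\skel X_1$ be a diffeomorphism that preserves the symplectic forms on Zariski tangent spaces. Then there is an exact symplectomorphism between neighbourhoods of the skeleta that takes $\skel X_0$ onto $\skel X_1$, and $\widehat X_0\cong\widehat X_1$.
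\end{theorem}

Finally, we return to mirror symmetry. Let $Z_\beta$ be an open Batyrev--Borisov complete intersection as in \cite[Theorem 1.1]{Koz}. Its skeleton is described by a fan $\Sigma$ and a sphere $S$ transverse to $\Sigma$. The pair $(S,\Sigma)$ is a fanifold, so \cite{GS23} associates to it a Weinstein manifold $\WW(S,\Sigma)$.

\begin{theorem}\label{thm:bbci}
The Liouville completion of $Z_\beta$ is exact symplectomorphic to $\WW(S,\Sigma)$.
\end{theorem}

This is the conjecture of \cite[Section 9.3]{Koz}, with isomorphisms understood as exact symplectomorphisms of completions.

\begin{remark}
We do not claim that the symplectomorphisms above preserve Liouville forms outside a compact set, or that they come from homotopies of Liouville domains. For the invariance of wrapped Fukaya categories under symplectomorphisms, see \cite{HS}. We also do not compute the Fukaya category of $\WW(\Lambda)$ for a general $\Lambda$.
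\end{remark}

\subsection{Relations to existing work}

The closest result is due to \'Alvarez-Gavela, Eliashberg and Nadler \cite[Theorem 3.27]{AGEN}, who prove uniqueness of symplectic thickenings for skeleta with \emph{arboreal} singularities. Givental \cite{Giv} proved local Darboux-type theorems for quasi-homogeneous Lagrangian singularities. Nadler \cite{Nad} showed that stratified Legendrian singularities can be deformed to arboreal ones without changing their categories of microlocal sheaves. His construction also runs by induction over strata, but its output is a new Legendrian rather than a convex neighbourhood of the old one. To our knowledge, the existence of Weinstein neighbourhoods was previously known only for particular classes of singularities; see \cite{Eli} for a survey of the subject. In the direction of Theorem \ref{thm:weinstein}, Eliashberg, Ogawa and Yoshiyasu \cite{EOY} proved that a stabilised convex symplectic manifold of the appropriate homotopy type is Weinstein. Our result needs no stabilisation.

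Several ingredients are classical. Theorem \ref{thm:main}(iii) is an instance of Mazur's infinite repetition trick, which was used in symplectic topology by Eliashberg and Gromov \cite{EG} and by Courte \cite{Cou}. The extension lemma in the appendix is a relative form of the Sullivan--McDuff criterion for a hypersurface to be of contact type \cite{Sul,McD87}, and its proof uses the Lax--Oleinik formula. Our regularity condition on strata is modelled on Verdier's condition (w) \cite{Ver} and refines the isotropy of normal cones from \cite[Chapter VIII]{KS}. Signs of actions are determined by curve selection, in the manner of Milnor \cite{Mil}. The new point is that positivity of the actions of \emph{all} chords of $\Lambda$ can be carried through an induction over the strata, and that it supplies exactly the freedom needed to attach the next handle.

\subsection{Summary of the paper}

In Section \ref{sec:sub}, we construct a stratification of $\Lambda$ that controls its secants, and we estimate their symplectic actions. This is the only place where subanalyticity is essential. Section \ref{sec:collapse} proves that Liouville collapses are unique. The heart of the paper is Section \ref{sec:existence}, where we show that the domains \eqref{eq:domain} are Weinstein; we give an outline in Section \ref{sec:outline} and the calculations in Section \ref{sec:calc}. Section \ref{sec:rigidity} proves Theorems \ref{thm:darboux} and \ref{thm:bbci}, and depends only on Section \ref{sec:collapse}. Appendix \ref{sec:app} contains the extension lemma.

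\section{Subanalytic isotropic sets}\label{sec:sub}

In this section, we establish the local properties of $\Lambda$ that will be needed later. Here and in Section \ref{sec:existence}, $\Lambda$ is as in Theorem \ref{thm:main} and $\dim M=2n$. Our sign conventions are $\iota_Z\omega=\lambda$ and $\omega(\,\cdot\,,X_H)=dH$, so that
\[
\lambda(X_H)=dH(Z)=:ZH .
\]

\subsection{Background}

We refer to \cite{BM,DM} for stratifications, triangulations, the genericity of Whitney's conditions, and curve selection in o-minimal structures. We also need the following two results.

\begin{proposition}[Wing lemma \cite{Loi,Paw}]\label{prop:wing}
Let $E\subset\R^k\times(\R^l\setminus0)$ be a bounded subanalytic set whose closure contains $V\times0$ for a non-empty open set $V\subset\R^k$. Then there are a non-empty open set $V'\subset V$ and an analytic map $w\colon V'\times(-\tau_0,\tau_0)\to\R^l$ with $w(q,0)=0$ and $(q,w(q,\tau))\in E$ for $\tau>0$.
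\end{proposition}

\begin{proposition}[Pfaffian closure \cite{Spe}]\label{prop:pfaff}
There is an o-minimal structure containing the globally subanalytic sets with the following property. If $h$ is a smooth function on a connected, globally subanalytic open subset of $\R^d$ and its partial derivatives are globally subanalytic, then $h$ is definable.
\end{proposition}

The word \emph{definable} will always refer to this structure. Note that $\omega$ pulls back to zero under any $C^1$ map with values in $\Lambda$, because on a dense open subset of its domain such a map locally takes values in a single stratum.

Replace $M$ by an open neighbourhood of $\Lambda$ that deformation retracts onto it. The integral of $\omega$ over every subanalytic $2$-simplex in $\Lambda$ vanishes, so $\omega$ is exact on $M$. After subtracting a closed form, we obtain a primitive $\lambda_*$ with no periods on $\Lambda$. Integrating it along subanalytic paths gives a function $g_*\colon\Lambda\to\R$ with $dg_*=\lambda_*$ on every submanifold contained in $\Lambda$. This function is continuous, since nearby points of $\Lambda$ are joined by short subanalytic paths in $\Lambda$.

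\begin{definition}
A \emph{gauge} is a pair $(\lambda,g)=(\lambda_*+dG,\,g_*+G|_\Lambda)$ with $G$ smooth. The \emph{action} of a path $\gamma$ in $M$ from $x\in\Lambda$ to $y\in\Lambda$ is
\[
\cA(\gamma):=\int_\gamma\lambda-g(y)+g(x).
\]
\end{definition}

The action does not depend on the gauge, and it can be computed using a gauge defined only near $\gamma$.

\begin{example}\label{ex:five}
Let $\Lambda\subset\R^2$ consist of four segments and an arc of a parabola, all passing through the origin with distinct tangents. Then no smooth Liouville field preserves $\Lambda$. Indeed, its linear part would fix five lines, so it would equal $\frac12\mathrm{id}$. By Sternberg's theorem, a local diffeomorphism $x\mapsto x+Q(x)+O(|x|^3)$ with $Q$ quadratic would then linearise the field and straighten all five arcs. Such a map changes the curvature of an arc with unit tangent $v$ by a multiple of the cubic form $\det(v,Q(v))$. This form vanishes in four directions, hence identically, so the parabola is not straightened.
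\end{example}

\subsection{Secant-regular stratifications}

Let $S\subset\Lambda$ be a subanalytic analytic submanifold and let $q\in S$. Since $S$ is isotropic, there is an analytic Darboux chart centred at $q$ in which $S$ is a linear subspace. We call such a chart \emph{adapted}. In it, we write
\[
x=\pi(x)+e(x),\qquad \pi(x)\in S,\quad e(x)\perp S,\qquad r(x):=|e(x)| .
\]

\begin{definition}
We say that $S$ is \emph{secant-regular} at $q$ if there is a constant $C$ such that
\begin{equation}\label{eq:secant}
|\omega(v,y-x)|\le C\bigl(r(x)+|y-x|\bigr)\,|y-x|
\end{equation}
for all $x,y\in\Lambda$ near $q$ and all unit vectors $v\in T_qS$.
\end{definition}

The condition can be written in any chart: take $\pi(x)$ to be the nearest point of $S$, evaluate $\omega$ at $\pi(x)$, and let $v$ range over $T_{\pi(x)}S$. A change of chart alters the left-hand side by terms that are absorbed in the right-hand side. So the condition is intrinsic. Using finitely many relatively compact analytic charts, we see that the set where it fails is subanalytic.

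\begin{lemma}\label{lem:generic}
The set of points where $S$ is not secant-regular is nowhere dense in $S$.
\end{lemma}

\begin{proof}
Otherwise, it contains an open set $V$ lying in an adapted chart. For $v$ in a basis of $TS$, consider the set $E_v$ of tuples $(q,e,u,\kappa)$ with $q\in V$, $e\perp S$, $0<|u|<1$ and $0<\kappa<1$ such that
\[
x=q+e\in\Lambda,\qquad y=x+u\in\Lambda,\qquad \kappa\,|\omega(v,u)|\ge(|e|+|u|)|u| .
\]
We may take $V$ to be a ball and restrict $e$ to a small ball, so that $E_v$ is bounded and subanalytic. The closures of these finitely many sets cover $V\times0$, so one of them contains an open subset of it. Proposition \ref{prop:wing} gives analytic functions $e,u,\kappa$ of $(q,\tau)$ that vanish at $\tau=0$ and take values in $E_v$ for $\tau>0$. After shrinking their domain, $(e,u)=\tau^aw_1$ and $u=\tau^bw_2$, where $a,b\ge1$ and $w_1,w_2$ are analytic and nowhere zero.

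Let $m=q+e+u/2$ be the midpoint and consider the $1$-form $\alpha=\omega(dm,u)$. It satisfies $d\alpha=x^*\omega-y^*\omega=0$.The function $\alpha(\partial_\tau)=\omega(\partial_\tau(e+u/2),u)$ is divisible by $\tau^{a+b-1}$. Hence so is $\partial_\tau\alpha(v)=\partial_v\alpha(\partial_\tau)$. As $\alpha(v)$ vanishes at $\tau=0$, we get $\alpha(v)=O(\tau^{a+b})$. On the other hand,
\[
\alpha(v)=\omega(v,u)+\omega(\partial_v(e+u/2),u)=\omega(v,u)+O(\tau^{a+b}).
\]
Therefore $\omega(v,u)=O(\tau^{a+b})$. This contradicts the definition of $E_v$, because $\kappa\to0$ as $\tau\to0$.
\end{proof}

Secant-regularity, like Whitney's conditions, passes to open subsets of $S$. The usual descending induction on dimension therefore gives the following.

\begin{proposition}\label{prop:strat}
There is a filtration $\emptyset=\Lambda_{-1}\subset\Lambda_0\subset\dots\subset\Lambda_n=\Lambda$ by compact subanalytic sets such that each stratum $S_k:=\Lambda_k\setminus\Lambda_{k-1}$ is an analytic $k$-manifold (possibly empty or disconnected) that is secant-regular at every point, and every pair of strata satisfies Whitney's conditions (a) and (b).
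\end{proposition}

We fix such a filtration from now on.

\subsection{Actions of secants}

For $x,y\in\Lambda$ in an adapted chart, let $A(x,y)$ be the action of the straight segment from $x$ to $y$. Write $u=y-x$ and $m=(x+y)/2$. Along a $C^1$ path in $\Lambda\times\Lambda$, Stokes' theorem gives
\begin{equation}\label{eq:var}
\dot A=\omega(\dot m,u).
\end{equation}
The function $A$ is definable. To see this, compute it in the gauge given by a linear primitive in the chart, decompose $\Lambda$ into analytic cells, and apply Proposition \ref{prop:pfaff} to $g$ on each cell.

\begin{lemma}\label{lem:local}
Let $S$ be a stratum and work in an adapted chart at $q\in S$.
\begin{enumerate}[(a)]
\item If $x_j\neq y_j$ in $\Lambda$ tend to $q$, then every limit of $(y_j-x_j)/|y_j-x_j|$ is $\omega$-orthogonal to $T_qS$.
\item For $x\in\Lambda$ near $q$ and $v\in T_qS$, we have $\omega(v,e(x))=O(r(x)^2)$.
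\item We have $A(\pi(x),x)=o(r(x)^2)$ as $x\to q$ in $\Lambda$.
\item Let $\kappa>0$. Then $A(x,y)>0$ for all $x,y\in\Lambda$ close enough to $q$ that satisfy
\[
0<|u|\le2r(m)\qquad\text{and}\qquad\omega(e(m),u)\ge\kappa\,r(m)|u| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is immediate from \eqref{eq:secant}, and (b) is the case $y=\pi(x)$.

Suppose that (c) or (d) fails. By curve selection, it fails along a definable curve $(x,y)\to(q,q)$ in $\Lambda\times\Lambda$ on which $0<|u|\le2r(m)$. In case (c), we take the pair $(\pi(y),y)$ and have $|A|\ge\varepsilon r(y)^2$ along the curve for some $\varepsilon>0$.

Parametrise the curve by $r=r(m)$ and write $m=\pi(m)+r\nu$ with $|\nu|=1$. A bounded definable function $h$ satisfies $rh'(r)\to0$ as $r\to0$. Indeed, the limit exists in $[-\infty,\infty]$, and $h$ would be unbounded if it were non-zero. Hence
\[
m'=v+\nu+o(1),\qquad v\in T_qS,\quad|v|=o(1/r).
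\]
By \eqref{eq:secant}, $\omega(v,u)=O(r|v||u|)=o(|u|)$. So \eqref{eq:var} becomes
\[
\frac{dA}{dr}=\omega(\nu,u)+o(|u|),
\]
and $A\to0$ as $r\to0$. In case (c), we have $u=2r\nu$, so $dA/dr=o(r)$ and $A=o(r^2)$. In case (d), we get $dA/dr\ge\kappa|u|/2>0$, so $A>0$. Both conclusions contradict the choice of the curve.
\end{proof}

\section{Uniqueness of Liouville collapses}\label{sec:collapse}

In this section, we show that a Liouville collapse determines its completion. The results hold for an arbitrary compact set $\Lambda$.

Let $X$, $Y$ be Liouville domains of the same dimension, and write $X^t:=\Phi^t(X)\subset\widehat X$. An embedding $j\colon X\to\widehat Y$ is \emph{exact} if $j^*\lambda_Y-\lambda_X$ is exact, and isotopies will always be through exact embeddings. Conjugating $j$ by the Liouville flows gives exact embeddings
\[
j^t:=\Phi^t_Y\circ j\circ\Phi^{-t}_X\colon X^t\to\widehat Y .
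\]
For $t\le t'$, the restriction of $j^{t'}$ to $X^t$ is isotopic to $j^t$. We therefore obtain a category $\mathcal L$ whose objects are Liouville domains and whose morphisms are isotopy classes of exact embeddings $X\to\widehat Y$. The composition is $[k]\circ[j]:=[k^t\circ j]$ for large $t$. An exact symplectomorphism of completions restricts to an isomorphism in $\mathcal L$. The converse is the repetition trick.

\begin{lemma}\label{lem:swindle}
If $X$ and $Y$ are isomorphic in $\mathcal L$, then $\widehat X\cong\widehat Y$.
\end{lemma}

\begin{proof}
Let $[j]$ and $[k]$ be mutually inverse. Suppose that $j'\colon X^a\to\widehat Y$ is isotopic to $j^a$. For all large $b$, the composition $k^b\circ j'$ is isotopic to $k^b\circ j^a=(k^{b-a}\circ j)^a$, and hence to the inclusion of $X^a$. An isotopy of exact embeddings extends to a compactly supported Hamiltonian isotopy of the target. So there is an embedding $k'\colon Y^b\to\widehat X$, isotopic to $k^b$, such that $k'\circ j'$ is the inclusion. The same holds with the roles of $j$ and $k$ exchanged.

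Applying this alternately, we obtain $a_i,b_i\to\infty$ and exact embeddings $j_i\colon X^{a_i}\to Y^{b_i}$ and $k_i\colon Y^{b_i}\to X^{a_{i+1}}$ such that $k_i\circ j_i$ and $j_{i+1}\circ k_i$ are the inclusions. Then $j_{i+1}$ extends $j_i$, and $k_{i+1}$ extends $k_i$. Their unions are mutually inverse symplectomorphisms. These are exact because $X\hookrightarrow\widehat X$ is a homotopy equivalence.
\end{proof}

\begin{proposition}\label{prop:unique}
Let $(W_s,\lambda_s)$ and $(V_s,\mu_s)$ be Liouville collapses onto $\Lambda$ such that $\lambda_1-\mu_1$ is exact near $\Lambda$. Then $\widehat W_s\cong\widehat V_{s'}$ for all $s,s'$.
\end{proposition}

\begin{proof}
We first show that the inclusion $W_a\to W_b$ is an isomorphism in $\mathcal L$ for $a<b$. By Moser's argument \cite[Proposition 11.8]{CE}, there is a smooth family of exact symplectomorphisms $h_s\colon\widehat W_s\to\widehat W_b$, $s\in[a,b]$, with $h_b=\mathrm{id}$. Since $W_a\subset W_s$, the maps $h_s|_{W_a}$ form an isotopy from the inclusion to the isomorphism $h_a|_{W_a}$.

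Both families are neighbourhood bases of $\Lambda$, so we can choose $V_d\subset W_c\subset V_b\subset W_a$ inside the region where $\lambda_1-\mu_1$ is exact. These inclusions are exact. The compositions $V_d\to V_b$ and $W_c\to W_a$ are isomorphisms, so $W_c\to V_b$ has both a left and a right inverse in $\mathcal L$. Now apply Lemma \ref{lem:swindle}.
\end{proof}

\section{Construction of Weinstein neighbourhoods}\label{sec:existence}

In this section, we prove Theorems \ref{thm:main} and \ref{thm:weinstein}.

\subsection{Set-up and notation}

For each $k$, fix a smooth function $\rho_k\ge0$ on $M$ that has zero set $\Lambda_k$, has non-degenerate Hessian in the directions normal to $S_k$, and equals $1$ outside a compact set. To construct it, take a function with these properties on $M\setminus\Lambda_{k-1}$ and multiply it by a positive function that decays fast enough along $\Lambda_{k-1}$.

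All functions $\psi$ below are smooth and equal to a positive constant outside one fixed compact subset of $M$. If $0$ is a regular value of $\psi$, a \emph{chord} on $\{\psi=0\}$ is a trajectory $\gamma\colon[0,t]\to\{\psi=0\}$ of $X_\psi$ with $t>0$ and both endpoints in $\Lambda$. Up to parametrisation, chords depend only on the domain $\{\psi\le0\}$.

\begin{definition}
We call $\psi$ \emph{$k$-admissible} if the following hold for $W=\{\psi\le0\}$.
\begin{enumerate}[({A}1)]
\item Zero is a regular value of $\psi$ and of its restriction to every stratum, and $\Lambda_{k-1}\subset\inte W$.
\item $W$ has a Weinstein structure whose Liouville form is the restriction of a gauge, with all indices at most $\dim\Lambda$.
\item Every chord on $\partial W$ has positive action.
\end{enumerate}
\end{definition}

The constant function $1$ is $0$-admissible, with $W=\emptyset$. The inductive step is as follows. We state it for sequences in order to get uniformity in families.

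\begin{proposition}\label{prop:step}
Let $\psi_j$ and $\psi$ be $k$-admissible, with $\psi_j\to\psi$ in $C^\infty$, and let $\delta_j>0$ tend to $0$. Then $\psi_j\rho_k-\delta_j$ is $(k+1)$-admissible for all large $j$.
\end{proposition}

\subsection{Outline of the proof}\label{sec:outline}

Passing from $\psi$ to $\psi\rho_k-\delta$ adds to $W$ a thin tube around the part of $S_k$ outside $W$. For this to be a Weinstein handle attachment, $S_k\cap\partial W$ must be isotropic for a contact form on $\partial W$. There is no reason for the given Liouville form to have this property. Condition (A3) is exactly what allows us to correct it by an exact form while keeping $\partial W$ of contact type (Lemma \ref{lem:gauge}). Conditions (A1) and (A2) then follow (Lemmas \ref{lem:cobordism} and \ref{lem:transverse}).

The main task is to recover (A3), since the tube creates new chords (Lemma \ref{lem:chords}). Chords that leave a small neighbourhood of $S_k$ are controlled by the old ones. Chords that wind around the tube by a definite angle have action comparable to the area of its cross-section, which dominates the variation of $g$. The remaining chords are very short, and they arise where sheets of $\Lambda$ are nearly tangent. These are handled by Lemma \ref{lem:local}.

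We now deduce the main results from Proposition \ref{prop:step}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We construct smooth families of $(k+1)$-admissible functions
\[
\psi_k^s=\psi_{k-1}^s\rho_k-\delta_k(s),\qquad s\in(0,1],
\]
starting from $\psi_{-1}^s=1$. Suppose that $\psi^s_{k-1}$ is given. By Proposition \ref{prop:step} and compactness of $[s_0,1]$, there is $b(s_0)>0$ such that $\psi_{k-1}^s\rho_k-\delta$ is $(k+1)$-admissible for all $s\in[s_0,1]$ and $0<\delta\le b(s_0)$. After decreasing $b(s_0)$, the corresponding domain also lies within distance $s_0$ of $\{\psi^s_{k-1}\le0\}\cup\Lambda_k$ in a fixed metric. We may assume that $b$ is non-decreasing. Choose a smooth function $\delta_k$ with $0<\delta_k\le b$ and $\delta_k'>0$.

By induction, $\partial_s\psi_k^s<0$. So the domains $W_s:=\{\psi_n^s\le0\}$ form a smooth, strictly nested family. Each contains $\Lambda$ in its interior and lies within distance $(n+1)s$ of it, so their intersection is $\Lambda$.

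The gauges whose Liouville field points outwards along $\partial W_s$ form a convex set, which is non-empty by (A2), and this condition is open in $s$. A partition of unity in $s$ gives a smooth family $\lambda_s$ of such gauges. Thus $(W_s,\lambda_s)$ is a normalised Liouville collapse, and (i) is (A2).

The inclusions $W_{s'}\subset W_s$ are homotopy equivalences, and $\Lambda$ also has a basis of neighbourhoods that deformation retract onto it. Interleaving the two bases gives (ii). Finally, the forms of two normalised collapses differ by a closed form without periods on $\Lambda$, which is exact near $\Lambda$. So (iii) follows from Proposition \ref{prop:unique}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weinstein}]
The domains $\Phi^{\log s}(X)$ form a Liouville collapse onto $\Lambda=\skel X$. Let $c$ be a subanalytic loop in $\Lambda$, parametrised to be piecewise $C^1$. The cylinder swept out by $c$ under the Liouville flow lies in $\Lambda$, so it has zero symplectic area. Hence $\int_c\lambda=\int_{\Phi^t(c)}\lambda=e^t\int_c\lambda$, and the collapse is normalised. Now apply Theorem \ref{thm:main}.
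\end{proof}

\subsection{Calculations}\label{sec:calc}

It remains to prove Proposition \ref{prop:step}. Write $\rho=\rho_k$, $S=S_k$, and
\begin{gather*}
W=\{\psi\le0\},\qquad S'=S\setminus\inte W,\qquad K=S\cap\partial W,\\
H=\psi\rho,\qquad H_j=\psi_j\rho,\qquad \Gamma_j=\{H_j=\delta_j\},\qquad N_j=\{\psi_j\ge0,\ H_j\le\delta_j\}.
\end{gather*}
By (A1), $S'$ is a compact manifold with boundary $K$. The new domain is $\{\psi_j\le0\}\cup N_j$, and its boundary is $\Gamma_j$. Every limit of points of the sets $N_j$ lies in $\partial W\cup S'$. In an adapted chart at a point of $S$, the function $\rho$ is comparable to $r^2$. The letters $c$ and $C$ denote positive constants independent of $j$.

\begin{lemma}\label{lem:model}
Near $S'$ there is a gauge $(\lambda_0,g_0)$ whose Liouville field $Z_0$ vanishes along $S$, such that $Z_0\rho\ge\frac34\rho$, and such that $g_0=o(\rho)$ on $\Lambda$ at every point of $S'$.
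\end{lemma}

\begin{proof}
The Hessian of $\rho$ is a metric on $TM/TS$. Lift the orthogonal complement of $TS^\omega/TS$ to a subbundle $P\subset TM|_S$. Since $TS$ pairs perfectly with $P$, we can correct the lift by a map $P\to TS$ to make it isotropic. Let $N=(TS\oplus P)^\omega$, so that $TS^\omega=TS\oplus N$.

Let $B$ be the endomorphism equal to $0$, $\frac12$ and $1$ on $TS$, $N$ and $P$ respectively, and let $E$ be a vector field that vanishes on $S$ and has linearisation $B$. Then $d\iota_E\omega=\omega$ at all points of $S$. By the relative Poincar\'e lemma, $\omega$ has a primitive $\lambda_0=\iota_E\omega+O(r^2)$ near $S'$. Since $N$ and $P$ are orthogonal for the Hessian, $Z_0\rho\ge\rho+O(r^3)$.

The closed form $\lambda_0-\lambda_*$ restricts to $-dg_*$ on $S$. So it equals $dG$ on a tubular neighbourhood, with $G|_S=-g_*$. This makes $\lambda_0$ a gauge with $g_0|_S=0$.

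For $x\in\Lambda$ in an adapted chart, put $e=e(x)$. Then
\[
g_0(x)=\int_{[\pi(x),x]}\lambda_0-A(\pi(x),x)=\tfrac12\omega(Be,e)+o(r^2)
\]
by Lemma \ref{lem:local}(c). By Lemma \ref{lem:local}(b), $e=z+O(r^2)$ with $z\in TS^\omega$. As $Bz\in\frac12z+TS$, we have $\omega(Bz,z)=0$. Hence $g_0(x)=o(r^2)$.
\end{proof}

Choose a metric on $S$, and a Morse function $f$ on a neighbourhood of $S'$ in $S$ that agrees with $\psi$ near $K$.

\begin{lemma}\label{lem:gauge}
There are a gauge $(\lambda,g)$ with Liouville field $Z$ and a constant $\varepsilon>0$ such that
\begin{enumerate}[(a)]
\item $Z\psi>0$ on $\partial W$;
\item near $S'$, we have $Z|_S=\varepsilon\nabla f$ and $Z\rho\ge\frac12\rho$;
\item $Z\psi+\frac12\psi>0$ on $S'$;
\item $|g|\le C\rho$ on $\Lambda$ near $S'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(\lambda_W,g_W)$ be the gauge from (A2). Its Reeb field $R$ on $\partial W$ is a positive multiple of $X_\psi$, so a gauge $\lambda$ satisfies (a) if and only if $\lambda(R)>0$. The field $R$ is nowhere tangent to $K$, because $S$ is isotropic and $d\psi|_{TS}\ne0$ along $K$. By (A3), a Reeb trajectory of time $t>0$ from $x\in K$ to $y\in K$ satisfies $g_W(y)-g_W(x)<t$.

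Lemma \ref{lem:extension} now gives a function $G$ on $\partial W$ with $G=g_W$ on $K$ and $RG<1$. Since $S$ is transverse to $\partial W$, we can extend $G$ to $M$ so that $G=g_W$ on $S$ near $S'$. The gauge $(\lambda',g')=(\lambda_W-dG,\,g_W-G)$ then has $\lambda'(R)>0$, and $g'=0$ on $S$ near $S'$.

Next, choose a function $F$ near $S'$ with $F|_S=0$ and $dF=\iota_{\nabla f}\omega$ at the points of $S$. Put
\[
(\lambda_1,g_1)=(\lambda_0+\varepsilon\,dF,\ g_0+\varepsilon F).
\]
Its Liouville field is $Z_1=Z_0+\varepsilon V$ with $V|_S=\nabla f$. As $V$ is tangent to $S$, we have $V\rho=O(\rho)$. So (b) holds for $Z_1$ when $\varepsilon$ is small. So does (c), because $V\psi>0$ near $K$ and $\psi$ is bounded below by a positive constant on the rest of $S'$. By Lemma \ref{lem:local}(b), $F=O(\rho)$ on $\Lambda$, so $g_1$ satisfies (d). Note also that $\lambda_1(R)>0$ near $K$.

It remains to interpolate. Near $S'$ we have $\lambda_1-\lambda'=dG_1$ with $G_1|_S=0$, so $|G_1|\le C\sqrt\rho$. For any $\eta>0$ there is a cut-off function $\chi$ with values in $[0,1]$, equal to $1$ near $S'$ and supported arbitrarily close to $S'$, such that $\sqrt\rho\,|d\chi|\le\eta$ along $\partial W$. Indeed, along $\partial W$ one can take a slowly varying function of $\log\rho$. The gauge $\lambda=\lambda'+d(\chi G_1)$ equals $\lambda_1$ near $S'$, and
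\[
\lambda(R)=(1-\chi)\lambda'(R)+\chi\lambda_1(R)+G_1\,d\chi(R)
\]
is positive when $\eta$ and the support of $\chi$ are small.
\end{proof}

We use this gauge for the rest of the section. Near $S'$, on the region $\psi_j\ge0$, we have
\[
ZH_j=\rho\,Z\psi_j+\psi_j\,Z\rho\ge\rho\,(Z\psi_j+\tfrac12\psi_j).
\]
At a point of $\partial W\setminus K$, we have $ZH=\rho\,Z\psi>0$. So Lemma \ref{lem:gauge} gives, for all large $j$,
\begin{equation}\label{eq:expand}
ZH_j\ge c\rho\qquad\text{on }N_j .
\end{equation}
In particular, $\Gamma_j$ is a regular level set and $Z$ points outwards along it.

\begin{lemma}\label{lem:cobordism}
For large $j$, the function $H_j-\delta_j$ satisfies (A2).
\end{lemma}

\begin{proof}
Extend $f$ to a smooth function $\tilde f$ on $M$ with $d\tilde f=0$ at the critical points of $f$. On $S$ near $S'$ we have $Z\tilde f=\varepsilon|\nabla f|^2$. At a critical point of $f$, both $Z$ and $d\tilde f$ vanish. So $Z\tilde f$ vanishes there to second order, and its Hessian is positive definite on $TS$.

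Put $\varphi=\tilde f+LH_j$. By \eqref{eq:expand}, $Z\varphi\ge Z\tilde f+Lc\rho$ on $N_j$. For a large constant $L$, the right-hand side is positive except at the critical points of $f$, where it has non-degenerate zeros. It follows that $\varphi$ is Morse on $N_j$ and that $Z$ is gradient-like for it. The indices are those of $f$, since $Z$ is expanding in the directions normal to $S$. The field $Z$ enters $N_j$ along $\{\psi_j=0\}$ and leaves along $\Gamma_j$. Modifying $\varphi$ in flow collars of these hypersurfaces makes it constant on each of them. Thus $(N_j,\lambda)$ is a Weinstein cobordism.

Now let $(\lambda^{(j)},\varphi^{(j)})$ be a Weinstein structure on $\{\psi_j\le0\}$ as in (A2), and write $\lambda=\lambda^{(j)}+dG$. Both Liouville fields increase $\varphi^{(j)}$ in a thin collar of the boundary. Let $\chi$ be a function of $\varphi^{(j)}$ that is supported in this collar and equals $1$ near the boundary. The Hamiltonian vector field of $\chi$ annihilates $\varphi^{(j)}$. So the derivative of $\varphi^{(j)}$ along the Liouville field of $\lambda^{(j)}+d(\chi G)$ is a convex combination of the two original derivatives. This gives a Weinstein structure on $\{\psi_j\le0\}$ whose form equals $\lambda$ near the boundary, and we glue it to $N_j$.
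\end{proof}

\begin{lemma}\label{lem:transverse}
For large $j$, the function $H_j-\delta_j$ satisfies (A1).
\end{lemma}

\begin{proof}
The function equals $-\delta_j$ on $\Lambda_k$, so only transversality needs proof. Suppose that it fails along a subsequence, at points $x_j\in\Gamma_j$ of a stratum $Y$, with $x_j\to x$.

If $x\in\partial W\setminus K$, then $dH_j\to\rho\,d\psi$ at $x$. By Whitney's condition (a), $d\psi$ vanishes on the stratum through $x$, which contradicts (A1) for $\psi$.

So $x\in S'$. Work in an adapted chart, put $r=r(x_j)$, and recall that $dH_j=\psi_j\,d\rho+\rho\,d\psi_j$. After passing to a subsequence, there are two cases.

Suppose that $\psi_j(x_j)/r\to\infty$. Whitney's condition (b) gives $w_j\in T_{x_j}Y$ with $w_j=e(x_j)/r+o(1)$. Then $dH_j(w_j)\ge c\psi_j(x_j)r-Cr^2>0$.

Suppose that $\psi_j(x_j)=O(r)$. Then $x\in K$, so there is $v\in T_xS$ with $d\psi(v)>0$. Whitney's condition (a) gives $w_j\in T_{x_j}Y$ tending to $v$. Then $d\rho(w_j)=o(r)$, so $dH_j(w_j)\ge cr^2-o(r^2)>0$.

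In both cases we have a contradiction.
\end{proof}

\begin{lemma}\label{lem:chords}
For large $j$, the function $H_j-\delta_j$ satisfies (A3).
\end{lemma}

\begin{proof}
Suppose not. Passing to a subsequence, we find trajectories $\gamma_j\colon[0,t_j]\to\Gamma_j$ of $X_{H_j}$ from $x_j\in\Lambda$ to $y_j\in\Lambda$ with $\cA(\gamma_j)\le0$. We may assume that $x_j\to x$, $y_j\to y$ and $t_j\to t\in[0,\infty]$. The points $x$ and $y$ lie in $\partial W\cup S'$.

We make two observations. First, $\lambda(\dot\gamma_j)=ZH_j\ge c\rho$ by \eqref{eq:expand}. Second,
\[
\frac{d}{d\tau}\rho(\gamma_j(\tau))=\rho\,d\rho(X_{\psi_j})=O(\rho^{3/2}).
\]
Hence, if $x\in S'$, then on every bounded time interval
\begin{equation}\label{eq:constant}
\gamma_j\to x,\qquad\rho(\gamma_j)=(1+o(1))\,\rho(x_j),\qquad\psi_j(\gamma_j)=(1+o(1))\,\psi_j(x_j).
\end{equation}
Here we used that $X_H=0$ on $S$ and that $\psi_j=\delta_j/\rho$ on $\Gamma_j$. When $x\in S'$, we work in an adapted chart at $x$ and write $r_j=r(x_j)$ and $u_j=y_j-x_j$. We now distinguish five cases.

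\smallskip
\emph{Case 1: $t=\infty$.} Cut $\gamma_j$ at time $t_j/2$ into two paths $\gamma_j^-$ and $\gamma_j^+$. Then
\[
\cA(\gamma_j)=\Bigl(\int_{\gamma_j^-}\lambda+g(x_j)\Bigr)+\Bigl(\int_{\gamma_j^+}\lambda-g(y_j)\Bigr).
\]
We show that the first bracket is positive for large $j$. The second is treated in the same way, with time reversed, and this gives the contradiction.

Suppose that $x\in S'$. By \eqref{eq:constant}, for any fixed $T$ the integral is eventually at least $\frac12cT\rho(x_j)$. Since $|g(x_j)|\le C\rho(x_j)$ by Lemma \ref{lem:gauge}(d), it suffices to take $T>2C/c$.

Suppose that $x\notin S'$. On bounded intervals, $\gamma_j$ converges to the forward trajectory $\gamma$ of $X_H$ from $x$. This is a reparametrised Reeb trajectory of $\lambda$ in $\partial W\setminus K$. The integrands are positive, so $\liminf\int_{\gamma_j^-}\lambda\ge\int_\gamma\lambda$. If the last integral is infinite, we are done because $g$ is bounded. If it is finite, then $\gamma$ converges to a point of $\partial W$ at which $X_H$ vanishes, that is, to a point of $K$. So $\gamma$ is a reparametrised chord on $\partial W$. As $g=0$ on $K$, condition (A3) for $\psi$ says that $\int_\gamma\lambda+g(x)>0$.

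\smallskip
\emph{Case 2: $t<\infty$ and $x\notin S'$.} If $t>0$, then $\gamma_j$ converges to a reparametrised chord on $\partial W$, so $\cA(\gamma_j)$ has a positive limit. If $t=0$, then $(y_j-x_j)/t_j\to\rho(x)X_\psi(x)\neq0$ in a chart at $x$. By Lemma \ref{lem:local}(a), $X_\psi(x)$ is $\omega$-orthogonal to the stratum through $x$. This means that $d\psi$ vanishes on that stratum at $x$, contrary to (A1).

\smallskip
\emph{Case 3: $t<\infty$ and $x\in K$.} Choose $v\in T_xS$ with $d\psi(v)>0$, viewed as a constant vector field. Along $\gamma_j$, we have $d\rho(v)=O(r_j^2)$ and $\psi_j\to0$. Therefore
\[
\omega(v,u_j)=\int_0^{t_j}dH_j(v)\,d\tau=\int_0^{t_j}\bigl(\rho\,d\psi_j(v)+\psi_j\,d\rho(v)\bigr)\,d\tau\ge c\,t_jr_j^2 .
\]
On the other hand, $|X_{H_j}|\le C(\psi_jr_j+r_j^2)$ along $\gamma_j$, so $|u_j|=o(t_jr_j)$. Then \eqref{eq:secant} gives $\omega(v,u_j)=o(t_jr_j^2)$, a contradiction.

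\smallskip
\emph{Case 4: $0<t<\infty$ and $x\in S'\setminus K$.} We compute the action in the gauge of Lemma \ref{lem:model}. Since $\psi(x)>0$ and $Z_0(x)=0$,
\[
\lambda_0(\dot\gamma_j)=\psi_j\,Z_0\rho+\rho\,Z_0\psi_j\ge c\,r_j^2 .
\]
Both $g_0(x_j)$ and $g_0(y_j)$ are $o(r_j^2)$. Hence $\cA(\gamma_j)\ge c\,t_jr_j^2-o(r_j^2)>0$.

\smallskip
\emph{Case 5: $t=0$ and $x\in S'\setminus K$.} Put $a_j=X_{H_j}(x_j)$. Since $\psi(x)>0$, the norm $|a_j|$ is comparable to $r_j$, and
\begin{equation}\label{eq:rotation}
\omega(e(x_j),a_j)=dH_j(e(x_j))\ge c\,r_j^2 .
\end{equation}
We have $u_j=t_ja_j+O(t_j^2r_j)$, so $|u_j|=o(r_j)$. Together with \eqref{eq:rotation}, this shows that $(x_j,y_j)$ satisfies the hypotheses of Lemma \ref{lem:local}(d) for a fixed $\kappa>0$. Thus $A(x_j,y_j)>0$.

It remains to compare the chord with the straight segment. Using the primitive $\frac12\omega(\,\cdot-x_j,d\,\cdot\,)$, which vanishes on the segment, and Taylor expanding $\gamma_j$, we get
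\begin{align*}
\cA(\gamma_j)-A(x_j,y_j)&=\tfrac12\int_0^{t_j}\omega(\gamma_j-x_j,\dot\gamma_j)\,d\tau\\
&=\tfrac1{12}t_j^3\,\Hess_{x_j}H_j(a_j,a_j)+O(t_j^4r_j^2).
\end{align*}
Here we used $\omega(\dot\gamma_j,\ddot\gamma_j)=\Hess H_j(\dot\gamma_j,\dot\gamma_j)$.

The Hessians converge to $\psi(x)\Hess_x\rho$, which is positive semidefinite with kernel $T_xS$. By \eqref{eq:rotation} and Lemma \ref{lem:local}(b), no limit of $a_j/|a_j|$ lies in $T_xS$. So the leading term is at least $c\,t_j^3r_j^2$. Hence $\cA(\gamma_j)>A(x_j,y_j)>0$ for large $j$, which is the final contradiction.
\end{proof}

Lemmas \ref{lem:cobordism}, \ref{lem:transverse} and \ref{lem:chords} together prove Proposition \ref{prop:step}.

\section{Rigidity of skeleta}\label{sec:rigidity}

In this section, we prove Theorem \ref{thm:darboux} and apply it to the skeleta that arise in mirror symmetry. No analyticity is assumed, which matters because the skeleta of \cite{Koz} are constructed using cut-off functions.

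\subsection{A Darboux theorem for skeleta}

The linear interpolation between two symplectic forms can degenerate, even when both vanish on $\Lambda$. We avoid this by imposing a convex condition on the extension of $f$.

\begin{proof}[Proof of Theorem \ref{thm:darboux}]
Write $\Lambda^i=\skel X_i$ and $\dim X_i=2n$. Let $J$ be an almost complex structure on $X_0$ compatible with $\omega_0$.

Fix $x\in\Lambda^0$. By Witt's theorem, $d_xf\colon T_x\Lambda^0\to T_{f(x)}\Lambda^1$ extends to a symplectic isomorphism $T_xX_0\to T_{f(x)}X_1$. This isomorphism is the differential of a local smooth extension $F_x$ of $f$. Indeed, in charts we may add to any extension a sum $\sum h_iw_i$, with $w_i$ constant vectors and $h_i$ vanishing on $\Lambda^0$, and this changes its differential by an arbitrary linear map that kills $T_x\Lambda^0$. The form $F_x^*\omega_1$ then tames $J$ near $x$.

Choose finitely many such extensions $F_\alpha$ and a subordinate partition of unity $\chi_\alpha$ near $\Lambda^0$. Embed $X_1$ in a Euclidean space, and let $F$ be $\sum\chi_\alpha F_\alpha$ followed by a smooth retraction onto $X_1$. At a point $x\in\Lambda^0$, we have $F=f$ and $dF=\sum\chi_\alpha\,dF_\alpha$, and all the $dF_\alpha$ agree on $T_x\Lambda^0$. Therefore
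\[
F^*\omega_1(u,Ju)=\sum\chi_\alpha\,F_\alpha^*\omega_1(u,Ju)>0\qquad\text{for }0\ne u\in T_x\Lambda^0 .
\]

Put $\tilde\lambda_t=(1-t)\lambda_0+tF^*\lambda_1$ and $\tilde\omega_t=d\tilde\lambda_t$. Let $L\subset\Lambda^0$ be a Lagrangian submanifold through $x$. The form $\tilde\omega_t$ vanishes on $T_xL$, and it pairs $T_xL$ non-degenerately with $JT_xL$. So $\tilde\omega_t$ is symplectic near $\Lambda^0$ for all $t\in[0,1]$. In particular, $F$ is an open embedding near $\Lambda^0$.

We claim that $\tilde\lambda_t$ vanishes on $TL$. The Liouville field of $X_0$ is tangent to $L$. Otherwise its flow would sweep out an $(n+1)$-dimensional submanifold inside $\Lambda^0$, which is a countable union of $n$-dimensional ones. As $L$ is Lagrangian, $\lambda_0|_{TL}=0$. The same argument applies to the Lagrangian $F(L)\subset\Lambda^1$, and the claim follows.

Define the Moser field by $\iota_{V_t}\tilde\omega_t=\lambda_0-F^*\lambda_1$. By the claim, $V_t$ is tangent to every such $L$. So the set of times at which an integral curve lies in $\Lambda^0$ is open as well as closed. The flow $\chi_t$ of $V_t$ therefore preserves $\Lambda^0$, and it is defined near $\Lambda^0$ up to time $1$. The map $F\circ\chi_1$ is the required exact symplectomorphism.

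It carries the Liouville collapse $\Phi^{-t}(X_0)$, for large $t$, to a Liouville collapse onto $\Lambda^1$. Proposition \ref{prop:unique} then gives $\widehat X_0\cong\widehat X_1$.
\end{proof}

\subsection{Fanifolds}

Let $\Sigma$ be a complete rational simplicial fan in $N_\R$, where $N$ is a lattice, and let $T$ be the compact torus with character lattice $N$. Each cone $\sigma$ determines a subtorus $\sigma^\perp\subset T$ and a quotient fan $\Sigma/\sigma$ in $(N/\sigma)_\R$. The FLTZ skeleton is $\LL_\Sigma=\bigcup_\sigma\sigma^\perp\times\sigma\subset T\times N_\R=T^*T$.

Let $S\subset N_\R$ be a closed submanifold transverse to the relative interior of every cone, and put $S_\sigma=S\cap\relint\sigma$. Then $(S,\Sigma)$ is a closed fanifold in the sense of \cite{GS23}. Define
\[
\LL(S,\Sigma):=\LL_\Sigma\cap(T\times S)=\bigsqcup_\sigma\sigma^\perp\times S_\sigma .
\]

A \emph{stratified chart} at $b\in S_\sigma$ is a chart $c=(c',c'')$ of $S$ near $b$, with values in $(N/\sigma)_\R\times\R^l$, that takes $S_\tau$ to $\relint(\tau/\sigma)\times\R^l$ for all $\tau\supset\sigma$. The map $(\theta,\xi)\mapsto(\theta,c(\xi))$ identifies the part of $\LL(S,\Sigma)$ over the chart with an open subset of
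\[
\LL_{\Sigma/\sigma}\times\R^l\subset T^*\sigma^\perp\times T^*\R^l .
\]
Under this identification, the standard symplectic form restricts on Zariski tangent spaces to the \emph{model form} $\langle dc'\wedge d\theta\rangle$. Its overall sign is immaterial, since $\theta\mapsto-\theta$ preserves $\LL(S,\Sigma)$.

\begin{definition}
A Liouville domain $X$ of dimension $2\dim S$ is \emph{modelled on $(S,\Sigma)$} if there are a diffeomorphism $\skel X\cong\LL(S,\Sigma)$ and a cover of $S$ by stratified charts, over each of which $\omega$ restricts on Zariski tangent spaces to the model form.
\end{definition}

\begin{proposition}\label{prop:fanifold}
If $X_0$ and $X_1$ are modelled on $(S,\Sigma)$, then $\widehat X_0\cong\widehat X_1$.
\end{proposition}

\begin{proof}
Near a point lying over $\xi\in S_\tau$, the set $\LL(S,\Sigma)$ is contained in $\tau^\perp\times S$. So the model form of a chart $c$ depends there only on the map
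\[
\nu_\tau:=dc'\bmod\tau\ \colon\ T_\xi S\to(N/\tau)_\R .
\]
At the point $(0,\xi)$, the Zariski tangent space is the whole tangent space of $\tau^\perp\times S$. So, conversely, the form determines $\nu_\tau$. Each $X_i$ therefore defines forms $\nu^i_\tau$ along all the strata, and these vanish on $TS_\tau$.

It suffices to find a diffeomorphism $k$ of $S$ that preserves every stratum and satisfies $k^*\nu^1_\tau=\nu^0_\tau$. Indeed, $(\theta,\xi)\mapsto(\theta,k(\xi))$ then satisfies the hypotheses of Theorem \ref{thm:darboux}, because the pieces $\sigma^\perp\times S_\sigma$ are Lagrangian.

Put $\nu^t=(1-t)\nu^0+t\nu^1$. We look for vector fields $V_t$ on $S$, tangent to the strata, such that
\begin{equation}\label{eq:normal}
\dot\nu^t_\tau+\mathcal L_{V_t}\nu^t_\tau=0\qquad\text{along each }S_\tau .
\end{equation}
Since $\nu^t_\tau(V_t)=0$ for such fields, local solutions can be patched with a partition of unity.

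Near $b\in S_\sigma$, take stratified charts $c_0$ and $c_1$ at $b$ that induce $\nu^0$ and $\nu^1$. After an affine change of $c_1''$, we may assume that both charts vanish at $b$ and that their differentials agree on $T_bS_\sigma$. Then $d(c_1\circ c_0^{-1})_0$ is the identity on $\R^l$. The induced map on $(N/\sigma)_\R$ preserves each ray of $\Sigma/\sigma$. These rays span, so all the eigenvalues are positive.

Hence $c_t=(1-t)c_0+tc_1$ is a chart near $b$ for all $t\in[0,1]$. It is stratified because cones are convex, and it induces $\nu^t$. The field defined by $dc_t(V_t)=-\dot c_t$ is tangent to the strata and solves \eqref{eq:normal} near $b$. We take $k$ to be the time-one flow of the patched field.
\end{proof}

\subsection{Batyrev--Borisov complete intersections}

It remains to check that both spaces in Theorem \ref{thm:bbci} are modelled on the same fanifold.

\begin{proof}[Proof of Theorem \ref{thm:bbci}]
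By \cite[Theorems 1.1 and 6.1]{Koz}, the Liouville manifold of $Z_\beta$ is the completion of a Liouville domain that embeds symplectically in $T^*T$ with skeleton $\LL(S,\Sigma)$. Here $S\subset N_\R$ is a sphere of half the real dimension of $Z_\beta$, transverse to the cones of $\Sigma$ \cite[Sections 6.2 and 9.3]{Koz}.

By transversality, the quotient map $S\to(N/\sigma)_\R$ is a submersion near $S_\sigma$. So it is the first component of a stratified chart at each point of $S_\sigma$. The canonical form of $T^*T$ restricts on $\sigma^\perp\times S$ to the model form of this chart. Thus the domain is modelled on $(S,\Sigma)$.

The manifold $\WW(S,\Sigma)$ is constructed in \cite[Section 4]{GS23} by attaching a handle $T^*\sigma^\perp\times T^*S_\sigma$ for each stratum. Its skeleton is glued from the pieces $\LL_{\Sigma/\sigma}\times S_\sigma$ along the standard inclusions, and each piece has a neighbourhood that is symplectically the standard one in $T^*\sigma^\perp\times T^*S_\sigma$; see \cite[Theorem 4.1]{GS23}, and \cite[Section 9.3]{Koz} for the resulting diffeomorphism with $\LL(S,\Sigma)$. In other words, it is modelled on $(S,\Sigma)$. This is the only property of the construction that we use. The theorem now follows from Proposition \ref{prop:fanifold}.
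\end{proof}

\begin{remark}
Proposition \ref{prop:fanifold} also shows that, up to exact symplectomorphism, $\WW(S,\Sigma)$ does not depend on the choices made in the handle attachments. Taking complete intersections of codimension one in Theorem \ref{thm:bbci} identifies the very affine hypersurfaces of Batyrev's construction with manifolds from \cite{GS23}.
\end{remark}

\appendix

\section{Extending functions along a flow}\label{sec:app}

In this appendix, we prove the extension result used in Lemma \ref{lem:gauge}.

\begin{lemma}\label{lem:extension}
Let $R$ be a vector field with flow $\phi_t$ on a closed manifold $Y$, and let $K\subset Y$ be a closed submanifold to which $R$ is nowhere tangent. Let $h$ be a smooth function on $K$ such that
\[
h(\phi_tx)-h(x)<t\qquad\text{whenever }t>0\text{ and }x,\phi_tx\in K .
\]
Then $h$ extends to a smooth function $G$ on $Y$ with $RG<1$.
\end{lemma}

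\begin{proof}
Extend $h$ smoothly to $Y$ so that $Rh=0$ at the points of $K$. We claim that there are $\eta\in(0,1)$ and a neighbourhood $U$ of $K$ such that
\begin{equation}\label{eq:slack}
h(\phi_tx)-h(x)\le(1-\eta)t\qquad\text{whenever }t\ge0\text{ and }x,\phi_tx\in U .
\end{equation}
Otherwise, there is a sequence of counterexamples $(x_j,t_j)$ with $\eta_j\to0$ and with both endpoints tending to $K$. The times $t_j$ are bounded because $h$ is. A positive limit of $t_j$ contradicts the hypothesis, and a zero limit contradicts $Rh|_K=0$.

Let $b\ge0$ be a smooth function that vanishes near $K$ and is at least $2\max|h|$ outside $U$. Define
\[
G_0(x):=\min_{t\ge0}\bigl((1-\eta)t+h(\phi_{-t}x)+b(\phi_{-t}x)\bigr).
\]
The minimum is attained in a fixed bounded range of $t$, so $G_0$ is Lipschitz. By construction, $G_0(\phi_tx)-G_0(x)\le(1-\eta)t$ for $t\ge0$.

Taking $t=0$ gives $G_0\le h+b$. On $U$ we also have $G_0\ge h$. This follows from \eqref{eq:slack} if $\phi_{-t}x\in U$, and from the choice of $b$ otherwise. So $G_0=h$ near $K$.

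Finally, we smooth $G_0$ away from $K$. In flow boxes for $R$, convolution preserves the inequality $RG_0\le1-\eta$. Near zeros of $R$, or in any chart, it preserves it up to an error that tends to zero with the smoothing parameter, since $G_0$ is Lipschitz. Patching the local smoothings with a partition of unity introduces a further error that also tends to zero. The result is a smooth function $G$ that equals $h$ near $K$ and satisfies $RG<1$.
\end{proof}

\end{document}
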